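\documentclass[12pt]{amsart}
\usepackage{amssymb, hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\SLd}{\mathrm{SL}_d}
\newcommand{\cS}{\mathcal S}
\newcommand{\cC}{\mathcal C}
\newcommand{\cT}{\mathcal T}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cM}{\mathcal M}
\newcommand{\cW}{\mathcal W}
\newcommand{\cD}{\mathcal D}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\tZ}{\widetilde{\mathcal Z}}
\newcommand{\PP}[1]{\widehat P_d^{(#1)}}
\newcommand{\Sk}{\operatorname{Sk}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\ch}{\operatorname{ch}}
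\newcommand{\Fr}{\operatorname{Fr}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\phi}{\varphi}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title[The center of the skein algebra]{The center of the $\SLd$--skein algebra\\ of a surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the center of the $\SLd$--skein algebra of every oriented surface of finite topological type, closed or not, for every $d\geq2$ and at every root of unity. It is generated by the loops around the punctures and by the threadings of power elementary polynomials along the links that satisfy a homological condition. This proves a conjecture of Bonahon and Higgins when the order of $q^{2/d}$ is coprime to $d$, and disproves it for all other orders. We also prove their second conjecture, by constructing a Frobenius homomorphism for the skein module of every oriented $3$--manifold.
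\end{abstract}

Fix an integer $d\geq 2$. The \emph{$\SLd$--skein module} $\cS^t(M)$ of an oriented $3$--manifold $M$ is the complex vector space spanned by the $\SLd$--webs in $M$, modulo the relations of Cautis, Kamnitzer and Morrison \cite{CKM}. It depends on a nonzero number $t=q^{1/d}$, and we follow the conventions of \cite{BH}. For an oriented surface $S$, stacking turns $\cS^t(S)=\cS^t(S\times[0,1])$ into an algebra, which quantizes the $\SLd$--character variety of $S$. The center of this algebra governs its finite-dimensional representations.

Some central elements exist for all $t$. These are the \emph{peripheral skeins}, represented by a loop around a puncture with a weight $i\in\{1,\dots,d-1\}$. Bonahon and Higgins \cite{BH} found many more at roots of unity. The \emph{reduced power elementary polynomial} $\PP{k,i}\in\Z[e_1,\dots,e_{d-1}]$ expresses the $i$--th elementary symmetric function of $\lambda_1^k,\dots,\lambda_d^k$ in terms of the elementary symmetric functions $e_j$ of $\lambda_1,\dots,\lambda_d$, when $\lambda_1\cdots\lambda_d=1$. To \emph{thread} a polynomial along a framed oriented knot, one replaces each of its monomials by parallel copies of the knot, with one copy of weight $j$ for each factor $e_j$. If the components $L_j$ of a framed oriented link $L$ carry weights $i_j$, we write $L^{[k]}$ for the result of threading $\PP{k,i_j}$ along each $L_j$, and $[L]$ for the homology class $\sum i_j[L_j]$.

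The main theorem of \cite{BH} says that $L^{[k]}$ is central if $t^{2k}=1$ and if $q^{2i}\neq1$ for $2\leq i\leq\frac d2$. That article ends with two conjectures. The first one predicts that, when $t^2$ has order $n$, the center is generated by the peripheral skeins and by the $K^{[n]}$ for weighted knots $K$. The second one predicts that $K\mapsto K^{[n]}$ extends to a homomorphism $\cS^1(S)\to\cS^t(S)$ when $t$ has order $n$ coprime to $2d$.

We settle both. Throughout the article $t$ is an arbitrary root of unity, and
$$
n=\operatorname{ord}(t^2),\qquad \delta=\gcd(n,d),\qquad \ell=n/\delta=\operatorname{ord}(q^2).
$$
Thus $\zeta=t^{2\ell}$ has order $\delta$.

\begin{thm}\label{thm:Center}
Let $S$ be a connected oriented surface of finite topological type. The center of $\cS^t(S)$ is generated by the peripheral skeins and by the skeins $L^{[\ell]}$, where $L$ ranges over the weighted links such that $[L]$ has intersection number $0$ modulo $\delta$ with every class of $H_1(S;\Z)$.
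\end{thm}

\begin{cor}\label{cor:Conjecture}
If $n$ is coprime to $d$, the center of $\cS^t(S)$ is generated by the peripheral skeins and by the $K^{[n]}$ for weighted knots $K$, for every such surface $S$. If $n$ is not coprime to $d$, this fails for the four-punctured sphere.
\end{cor}

The next two results hold in every oriented $3$--manifold $M$.

\begin{thm}\label{thm:Frobenius}
Suppose that $\ell$ or $d$ is odd, and set $\eta=t^{\ell^2}$. There is a linear map $\Phi\colon\cS^\eta(M)\to\cS^t(M)$ such that $\Phi(L)=L^{[\ell]}$ for every weighted link $L$. For a thickened surface it is an algebra homomorphism. If the order of $t$ is coprime to $2d$, then $\eta=1$ and this homomorphism has central image.
\end{thm}

When $\ell$ and $d$ are both even, the same holds after a sign change in the source; see Remark~\ref{rem:Even}.

\begin{thm}\label{thm:Transparent}
Let $W\subset M$ be a web and let $K$ be a knot of weight $i$ disjoint from $W$. Passing $K$ through an edge of $W$ of weight $j$ multiplies $K^{[\ell]}\sqcup W\in\cS^t(M)$ by $\zeta^{\pm ij}$, the sign being determined by that of the crossing change. If $t^{2k}=1$, it leaves $K^{[k]}\sqcup W$ unchanged.
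\end{thm}

In particular, the hypothesis $q^{2i}\neq1$ of \cite{BH} is not needed.

For $d=2$, the Frobenius homomorphism is due to Bonahon and Wong \cite{BW} (see also \cite{Le}), and the center was computed by Frohman, Kania-Bartoszy\'nska and L\^e \cite{FKL}. For $d=3$, Higgins \cite{Hig} constructed the Frobenius homomorphism, and Kim and Wang \cite{KW} computed the center for punctured surfaces. For general $d$, Kim, L\^e and Wang \cite{KLW} constructed a Frobenius homomorphism for stated skein modules of marked $3$--manifolds, and identified it with threading when $[d]_q!\neq0$. For unmarked surfaces, their map is defined on a quotient of the skein algebra.

On the algebraic side, Ganev, Jordan and Safronov \cite{GJS} studied the Azumaya loci of quantum character varieties at good roots of unity of odd order. Under similar hypotheses, Baseilhac, Faitg and Roche \cite{BFR} computed the centers of quantum graph algebras and of their invariants under the small quantum group, and they announce further work on the invariants under the full quantum group. To our knowledge, Theorem~\ref{thm:Center} is new for $d\geq4$, and for closed surfaces when $d=3$.

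Theorems~\ref{thm:Frobenius} and~\ref{thm:Transparent} come from a three-dimensional form of the Hopf trace formula, which lets us color a skein by a complex of tilting modules (\S\ref{sect:Complexes}). For Theorem~\ref{thm:Center}, we study an algebra of stated skeins in \S\S\ref{sect:Stated}--\ref{sect:Encircle}, and then treat three cases. For punctured surfaces (\S\ref{sect:Punctured}) we adapt the double centralizer argument of \cite{BFR}. For closed surfaces of genus at least $2$ (\S\ref{sect:Closed}) we use Hamiltonian reduction as in \cite{GJS}. The main difficulty there is to show that the skein algebra equals this reduction and has no torsion, although taking invariants is not exact. For the torus (\S\ref{sect:Torus}) the moment map is not flat, and we use quantum loop algebras instead.

\section{Webs and modules over the quantum group}\label{sect:Prelim}

\subsection{Tilting modules}
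Let $P\supset Q$ be the weight and root lattices of $\SLd$, with simple roots $\alpha_i$ of square length $2$ and fundamental weights $\omega_i$. The \emph{class} $|\lambda|\in P/Q=\Z/d$ is normalized by $|\omega_i|=i$. Let $U$ be Lusztig's quantum group of $\mathfrak{sl}_d$ with divided powers, specialized at $q$ \cite{Lus}. All $U$--modules are $P$--graded and are unions of finite-dimensional submodules. The finite-dimensional ones form a ribbon category $\cC$, whose braiding is the flip composed with
\begin{equation}\label{eq:R}
R=q^{(\wt,\wt)}\Bigl(1+(q-q^{-1})\sum_iE_i\otimes F_i+\cdots\Bigr).
\end{equation}
The omitted terms raise the first factor and lower the second one by a sum of at least two simple roots. Put $E_i'=(q-q^{-1})E_i$ and $F_i'=(q-q^{-1})F_i$. The coefficients of $R^{\pm1}$ lie in the finite-dimensional Hopf algebra $H$ of operators generated by the $E'_i$, the $F'_i$ and the $K_\lambda$ with $\lambda\in P$.

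A module $X$ is \emph{good} if $\Ext^1(\Delta,X)=0$ for every Weyl module $\Delta$. An object of $\cC$ is \emph{tilting} if it and its dual are good. Let $\cT$ be the category of tilting modules. Let $\cO=\int^{X\in\cC}X^*\otimes X$ be the quantized coordinate algebra of $\SLd$, with its two commuting actions of $U$. We use the following standard facts, for $U$ and for $U\otimes U$; see \cite{Don,AST}.
\begin{enumerate}
\item[(G1)] Tensor products of good modules are good, and so is the quotient of a good module by a good submodule. For $T\in\cT$, the functor $\Hom(T,-)$ is exact on short exact sequences of good modules.
\item[(G2)] Each Weyl module embeds in a tilting module, with a quotient filtered by Weyl modules. Each object of $\cC$ is a quotient of a tilting module. The functor $K^b(\cT)\to D^b(\cC)$ is an equivalence.
\item[(G3)] The algebra $\cO$ and the homogeneous components of the quantum matrix algebra $\cO_q(\mathrm{Mat}_d)$ are good $U\otimes U$--modules.
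\end{enumerate}

For a linear ribbon category $\mathcal B$, let $\Sk_{\mathcal B}(M)$ be the span of the $\mathcal B$--colored ribbon graphs in $M$, modulo the relations given by evaluation in balls. It is functorial in $\mathcal B$, and does not change if direct sums and summands are added to $\mathcal B$. For every $q$, the web category is the full subcategory of $\cC$ generated by the exterior powers $\Lambda^i$ of $V=\Lambda^1$, and $\cT$ is obtained from it by adding sums and summands \cite{CKM,Eli}. Therefore
$$\cS^t(M)=\Sk_\cT(M).$$
We use the usual gluing rules for skein modules \cite{Wal,Coo}: cutting along a surface gives a coend over the skein category of that surface, and attaching a $2$--handle imposes the handle slide relations.

\subsection{Frobenius modules and transparent modules}
Let $\cF\subset\cC$ consist of the modules whose weights are in $\ell P$ and on which the $E_i'$ and $F_i'$ vanish. Pullback by Lusztig's Frobenius map identifies $\cF$ with the semisimple category of modules at the parameter $\eta=t^{\ell^2}$, for which $\eta^d=\pm1$; see \cite[Chapters 33 and 35]{Lus} and \cite{Neg}. The pullback $\Fr^*\Lambda^i$ has character $\PP{\ell,i}$. By \eqref{eq:R}, the braiding of an object of $\cF$ with any module is the flip multiplied by $q^{(\wt,\wt)}$. Also,
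\begin{equation}\label{eq:Phase}
q^{2(\ell\lambda,\nu)}=\zeta^{-|\lambda||\nu|}\qquad\text{for }\lambda,\nu\in P.
\end{equation}
Set
$$P^\flat=\{\lambda\in P: q^{2(\lambda,\nu)}=1\text{ for all }\nu\in P\}=\{\ell\lambda:\delta\text{ divides }|\lambda|\}.$$
The first description shows that $P^\flat\cap Q=\ell Q$.

For a module $X$, let $X^\flat$ be the set of $x\in X$ such that the double braiding fixes $x\otimes y$ for all $y\in Y\in\cC$. It is a submodule, being an intersection of kernels of morphisms $X\to X\otimes Y\otimes Y^*$. We call $X$ \emph{transparent} if $X^\flat=X$.

\begin{lem}\label{lem:Flat}
The module $X^\flat$ is spanned by the vectors of weight in $P^\flat$ that are killed by all $E_i'$ and $F_i'$.
\end{lem}
\begin{proof}
The condition on $x$ is $R(x\otimes y)=R_{21}^{-1}(x\otimes y)$. Let $y$ have weight $\nu$. In the second factor, the left side has weights at most $\nu$ and the right side has weights at least $\nu$. Comparing the components of weights $\nu$, $\nu-\alpha_i$ and $\nu+\alpha_i$ gives the three conditions. Conversely, $R$ and $R_{21}$ act diagonally when these conditions hold.
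\end{proof}

The two actions on $\cO$ have the same transparent part $\cO^\flat$, which is spanned by the matrix coefficients of the transparent modules.

\section{Skeins colored by complexes}\label{sect:Complexes}

Write $\ch X\in\Z[e_1,\dots,e_{d-1}]$ for the character of $X\in\cC$.

\begin{prop}\label{prop:Trace}
There is a linear map $\Theta\colon\Sk_\cC(M)\to\cS^t(M)$, compatible with embeddings and disjoint unions, with the following property. If a graph is the disjoint union of a web $W$ and of knots $K_j$ colored by $X_j\in\cC$, its image is obtained by keeping $W$ and threading $\ch X_j$ along each $K_j$.
\end{prop}

\begin{proof}
We can assume $M$ connected. Consider first the bounded graded objects of $\cT$, with the Koszul sign rule. They form the tensor product of $\cT$ with the category of graded vector spaces. The latter is symmetric with trivial twist, so a closed graph colored by it has a numerical value that does not depend on the embedding. Multiplying by this value, we get a map from the skein module of graded objects to $\Sk_\cT(M)$. By forgetting differentials, we obtain a value in $\Sk_\cT(M)$ for every graph colored by bounded complexes in $\cT$ and chain maps.

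We claim that this value is zero if one coupon is null-homotopic. Gather all the coupons in a ball and evaluate the content of the ball. We obtain a graph with a single coupon $f\in\End(X_1\otimes\dots\otimes X_r)$, whose $i$--th output is joined to its $i$--th input by a band in $M$. Null-homotopic maps form a tensor ideal, so $f=\partial h+h\partial$ for some $h$. The value of the graph is
$$\sum_{k_1,\dots,k_r}(-1)^{k_1+\dots+k_r}\,\Gamma(f_{k_1\dots k_r}),$$
where $f_{k_1\dots k_r}$ is the diagonal block of $f$ on $X_1^{k_1}\otimes\dots\otimes X_r^{k_r}$, and where $\Gamma(f')$ is the same graph with coupon $f'$. The differential $\partial$ is the sum of the differentials $\partial_i$ of the $X_i$, with signs $(-1)^{k_1+\dots+k_{i-1}}$. Sliding $\partial_i$ along the $i$--th band turns a term of $\partial h$ into a term of $h\partial$, and changes $k_i$ by $1$. So the terms cancel in pairs.

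The value therefore defines a map $\Sk_{K^b(\cT)}(M)\to\Sk_\cT(M)$. The equivalence in (G2) is a ribbon functor, and so is $\cC\to D^b(\cC)$. We let $\Theta$ be the composition
$$\Sk_\cC(M)\to\Sk_{D^b(\cC)}(M)\cong\Sk_{K^b(\cT)}(M)\to\Sk_\cT(M).$$
It does not change the $\cT$--colored components. If $X\in\cC$ corresponds to the complex $T^\bullet$, it replaces a knot colored by $X$ with the alternating sum of the same knot colored by the $T^k$. Tilting modules are determined by their characters, and tensor products correspond to parallel copies. So this alternating sum is the threading of $\sum(-1)^k\ch T^k=\ch X$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Transparent}]
The skein $K^{[\ell]}\sqcup W$ is the image under $\Theta$ of the union of $W$ and of $K$ colored by $\Fr^*\Lambda^i$. By \eqref{eq:Phase}, the double braiding of $\Fr^*\Lambda^i$ with $\Lambda^j$ is the scalar $\zeta^{-ij}$. If $t^{2k}=1$, all the weights in $\PP{k,i}$ belong to $P^\flat$. So this polynomial is an integral combination of characters of transparent modules, and the same argument applies.
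\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Frobenius}]
The functor $\Fr^*$ is braided, because $q^{(\ell\lambda,\ell\nu)}=\eta^{d(\lambda,\nu)}$. Let $\rho=\sum\omega_i$. On a vector of weight $\ell\lambda$, the pivotal elements of its source and of its target act by $q^{\ell^2(2\rho,\lambda)}$ and $q^{\ell(2\rho,\lambda)}$. Now $q^\ell=\pm1$, and $(2\rho,\lambda)$ is even when $d$ is odd. So these scalars agree when $\ell$ or $d$ is odd, and then $\Sk_\cF(M)=\cS^\eta(M)$. Define $\Phi$ as the composition of $\Sk_\cF(M)\to\Sk_\cC(M)$ with $\Theta$. Its first two properties follow from Proposition~\ref{prop:Trace}. If the order of $t$ is coprime to $2d$, this order is $\ell$, so that $\eta=\zeta=1$ and all objects of $\cF$ are transparent.
\end{proof}

\begin{rem}\label{rem:Even}
If $\ell$ and $d$ are even, the same construction gives $\Phi\colon\Sk_\cF(M)\to\cS^t(M)$. Here $\cF$ is the category at the parameter $\eta$, with its pivotal structure multiplied by $(-1)^{|\lambda|}$.
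\end{rem}

Theorem~\ref{thm:Transparent} shows that the elements listed in Theorem~\ref{thm:Center} are central. Indeed, moving $L^{[\ell]}$ from above a web to below it multiplies their product by $\zeta$ raised to their intersection number, up to the sign of the exponent. It remains to show that these elements generate the center.

\section{Stated skeins}\label{sect:Stated}

\subsection{The algebra $\cL$}
Let $\Sigma$ be a compact connected oriented surface of genus $g$, with boundary components $\partial_0,\dots,\partial_{p-1}$ and a base point $*\in\partial_0$. Present $\Sigma$ as a disk with $m=2g+p-1$ bands. There are $g$ interlaced pairs of \emph{genus bands}, followed by one band with adjacent feet around each $\partial_j$ with $j\geq1$. We assume $m\geq1$.

Let $\cL$ be spanned by the $\cC$--colored ribbon graphs in $\Sigma\times[0,1]$ with ends on the segment $*\times[0,1]$, equipped with a \emph{state}, namely a vector in the tensor product of the colors of the ends. We impose linearity in the state, the local relations, and the rule that a piece of graph adjacent to the segment can be absorbed in the state. Stacking and the action of $U$ on states make $\cL$ an algebra in the category of $U$--modules. This is the quantum graph algebra, or internal skein algebra, of \cite{BBJ,Coo,BFR}.

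Cutting along the bands gives
$$\cL=\cO^{\otimes m}.$$
Each band contributes two \emph{legs} $X^*$ and $X$, one at each foot, and $U$ acts on each leg. We number the legs from $1$ to $2m$ in the order of the feet, which is also the order of increasing height along the segment. The product $xy$ is the ordinary product in $\cO^{\otimes m}$, preceded by a sequence of $R$--matrices that shuffles the legs of $x$ over those of $y$. With a suitable convention, there is one $R$--matrix for leg $b$ of $x$ and leg $a$ of $y$ whenever $a<b$, and for each band there is one more with $a=b$.

A closed component of a graph can be cut open at the segment, and then only contributes through the quantum trace of its color in $\cO$. Its color can therefore be replaced by its character. In particular, in $\cL$, coloring a knot by $\Fr^*\Lambda^i$ is the same as threading $\PP{\ell,i}$.

\begin{lem}\label{lem:GoodKernel}
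Let $f\colon X\to X'$ be a map between good modules such that $\Hom(T,f)$ is surjective for all tilting $T$. Then $f$ is surjective and its kernel is good.
\end{lem}
\begin{proof}
Surjectivity follows from (G2). A map from a Weyl module $\Delta$ to $X'$ extends to a tilting module containing $\Delta$, again by (G2), and thus lifts to $X$. Hence $\Ext^1(\Delta,\ker f)=0$.
\end{proof}

\begin{prop}\label{prop:Invariants}
For $T\in\cT$, the module of $\cT$--colored skeins in $\Sigma\times[0,1]$ with one end on the segment, colored by $T$, is $\Hom_U(T,\cL)$. In particular $\cS^t(\Sigma)=\cL^U$. Moreover, the map $\bigoplus_{T\in\cT}T^*\otimes T\to\cO$ is surjective and has a good kernel.
\end{prop}
\begin{proof}
Consider the complex of $U\otimes U$--modules
$$\bigoplus_{T',T''\in\cT}\Hom(T',T'')\otimes T''^*\otimes T'\longrightarrow\bigoplus_{T'\in\cT}T'^*\otimes T'\longrightarrow\cO\longrightarrow0$$
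associated to the coend over $\cT$. For $T_1,T_2\in\cT$ we have $\Hom_{U\otimes U}(T_1\boxtimes T_2,\cO)=\Hom_U(T_2,T_1^*)$. By the Yoneda lemma, the complex becomes exact under $\Hom_{U\otimes U}(T_1\boxtimes T_2,-)$. Two applications of Lemma~\ref{lem:GoodKernel} show that it is exact, with good kernels. By (G1), it stays exact if we tensor it with good modules, in any order of the factors, and apply $\Hom_U(T,-)$.

Our skein module is the coend, over one tilting color for each band, of the space of morphisms from $T$ to the tensor product of the legs. Apply the preceding observation to one band at a time.
\end{proof}

When $\Sigma$ is the annulus we write $\cA$ for $\cL$. Filling in the hole gives an algebra homomorphism $\varepsilon\colon\cA\to\C$, the counit of $\cO$. The algebra $\cA^U$ is the polynomial ring on the core loops of weights $1,\dots,d-1$; see \cite{KLW}. Loops parallel to $\partial_j$ define algebra homomorphisms $\mu_j\colon\cA\to\cL$, and the $\mu_j(\cA^U)$ generate the algebra of peripheral skeins. The map $\mu=\mu_0$ is the \emph{moment map}.

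\subsection{Central subalgebras}\label{sect:Signs}
All the weights of $\cL$ are in $Q$. To remove signs, choose an integral bilinear form on $Q$ such that $\langle\alpha,\beta\rangle+\langle\beta,\alpha\rangle=(\alpha,\beta)$. On modules with weights in $Q$, we modify the tensor structure of the forgetful functor by $q^{-\langle\ ,\ \rangle}$. So, from now on, the product of two weight vectors $x$, $y$ in $\cL$ or $\cA$ is multiplied by $q^{-\langle\wt x,\wt y\rangle}$. This does not affect products with invariants.

Since $q^{2\langle\alpha,\beta\rangle}=1$ when $\alpha$ or $\beta$ is in $\ell Q$, the braiding of a transparent module with another module now becomes the plain flip. By Tannaka duality, the objects of $\cF$ with weights in $\ell Q$ form the representation category of a connected reductive group $G$. This group has the tensor product rules of $\mathrm{PGL}_d$, so $G=\mathrm{PGL}_d$ \cite{KLV}. Consequently, if $X$ has weights in $Q$, then $G$ acts on $X^\flat$ and $X^U=(X^\flat)^G$.

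The graphs colored by representations of $G$ span a central subalgebra
$$\cZ=\C[G^m]\subset\cL,$$
the ring of functions on $\Hom(\pi_1\Sigma,G)$. On $\C[G]\subset\cA$, the map $\mu_j$ is the pullback by the holonomy along $\partial_j$, and $\varepsilon$ is evaluation at $1$.

Let $\cA_\cF\subset\cA^\flat$ be the span of the coefficients of the objects of $\cF$, and set
$$\tZ=(\cO^\flat)^{\otimes2g}\otimes\cA_\cF^{\otimes(p-1)}\subset\cL.$$
This is also a central subalgebra. Indeed, transparent strands pass through any graph. A graph using only the band around $\partial_j$ can be pushed into a collar of $\partial_j$, except for a tail leading to the segment, and this tail is transparent for an element of $\cA^\flat$.

Grade $\tZ$ by giving the degree $|\lambda|$, on each band, to the coefficients of the simple object of $\cF$ with highest weight $\ell\lambda$. The part of degree $0$ is $\cZ$. By the antipode identity, the product of two parts of opposite degrees contains $1$. Therefore $\Spec\tZ\to G^m$ is a finite \'etale cover.

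\begin{lem}\label{lem:Domain}
The algebra $\cL$ is a domain, and is a finitely generated projective $\cZ$--module.
\end{lem}
\begin{proof}
The ordinary algebra $\cO^{\otimes m}$ is a domain, graded by the weights of the $2m$ legs. Filter it by $\sum_a a\,\mathrm{ht}(\wt_a)$, where $\wt_a$ is the weight of leg $a$ and ht is the height. In an $R$--matrix between legs $a<b$, all nondiagonal terms strictly increase this quantity. The $R$--matrices with $a=b$ do not change the isomorphism type of $\cO$, because $R$ is the coboundary of the quantum Weyl group element \cite{KR}. So the graded algebra of $\cL$ is a twist of $\cO^{\otimes m}$ by a bicharacter, and is a domain.

The $2d\ell$--th powers of the generators of $\cO_q(\mathrm{Mat}_d)^{\otimes m}$ generate a central polynomial ring, over which this algebra is free of finite rank. Their images lie in $\cZ$ and have leg weights in $2\ell Q$, so they act on $\cL$ by the ordinary multiplication of $\cO^{\otimes m}$. The latter is the quotient of $\cO_q(\mathrm{Mat}_d)^{\otimes m}$ by a regular sequence of $m$ central elements $\det_q-1$. Hence $\cL$ is a finitely generated Cohen--Macaulay $\cZ$--module of dimension $m(d^2-1)$. Since $\cZ$ is regular of this dimension, $\cL$ is projective.
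\end{proof}

In particular $\Spec\cA_\cF$ is a connected \'etale cover of $G$ of degree $d$, so that $\cA_\cF=\C[\SLd]$, equivariantly for conjugation. Each $\mu_j$ sends $\cA_\cF$ to $\tZ$, and so gives a lift $\Spec\tZ\to\SLd$ of the holonomy along $\partial_j$.

\subsection{The moment map}
An arc parallel to $\partial_0$ can be slid from above a graph to below it. In the process, one end of the arc passes in front of the ends of the graph, and the other one passes behind. For $\phi\otimes y\in Y^*\otimes Y$, this gives
\begin{equation}\label{eq:Moment}
\mu(\phi\otimes y)\,x=\sum x'\,\mu(\phi'\otimes y'),
\end{equation}
where $\sum x'\otimes\phi'\otimes y'$ is obtained from $\phi\otimes y\otimes x$ by an inverse braiding on $y\otimes x$, followed by a braiding with $\phi$ \cite{BBJ}. The first operation lowers $y$ and raises $x$. The second one raises $\phi$ and lowers $x$. (The mirror convention exchanges raising and lowering, which does not affect the argument.)

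Let $y\in\Lambda^{d-i}$ be a lowest weight vector and let $\phi$ be the dual vector, which is a highest weight vector. Set $\kappa_i=\phi\otimes y$, $a_i^+=\phi\otimes E_iy$ and $a_i^-=F_i\phi\otimes y$. For $x\in\cL$ of weight $\nu$, formulas \eqref{eq:R} and \eqref{eq:Moment} give
\begin{equation}\label{eq:Corner}
\begin{aligned}
\mu(\kappa_i)\,x&=q^{2(\omega_i,\nu)}x\,\mu(\kappa_i),\\
\mu(a_i^+)\,x-b_+\,x\,\mu(a_i^+)&=c_+\,(E_i'x)\,\mu(\kappa_i),\\
\mu(a_i^-)\,x-b_-\,x\,\mu(a_i^-)&=c_-\,(F_i'x)\,\mu(\kappa_i).
\end{aligned}
\end{equation}
Here $b_\pm$ and $c_\pm$ are nonzero scalars depending on $i$ and $\nu$. With the modified product, $b_+=q^{2(\omega_i,\nu)-2\langle\alpha_i,\nu\rangle}$ and $b_-=q^{2(\omega_i,\nu)-2\langle\nu,\alpha_i\rangle}$. So $b_\pm=1$ when $\nu\in\ell Q$.

The elements $\kappa_i$ correspond to Cartan elements under the usual embedding of $\cA$ in the quantum group at generic $q$ \cite[\S7.1]{Jos}. Their products are therefore the extreme matrix coefficients of highest weight modules. In particular $\kappa_i^{d\ell}$ belongs to $\C[G]$ and does not vanish at $1$. Hence $\mu(\kappa_i)\neq0$.

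\begin{lem}\label{lem:Commutant}
The centralizer of $\mu(\cA)$ in $\cL$ is $\cL^\flat$. In particular, the center of $\cA$ is $\cA^\flat$.
\end{lem}
\begin{proof}
By \eqref{eq:Moment}, $\cL^\flat$ commutes with $\mu(\cA)$. Conversely, the centralizer is graded by weights. Since $\cL$ is a domain, \eqref{eq:Corner} shows that a weight vector in it has weight in $\ell Q$, and then that it is killed by the $E_i'$ and $F'_i$. Apply Lemma~\ref{lem:Flat}.
\end{proof}

\section{Encircling the legs}\label{sect:Encircle}

Let $\mathfrak u\subset H$ be the span of the operators obtained from the double braidings with all $Y\in\cC$ by taking a matrix coefficient in $Y$. It is a coideal subalgebra of $H$. Writing $\varepsilon$ for the counit, $X^\flat=\{x:ux=\varepsilon(u)x\text{ for all }u\in\mathfrak u\}$.

For $u\in\mathfrak u$, let $u^{[k]}$ be the operator on $\cL$ given by the action of $u$ on the tensor product of the legs $k,\dots,2m$. We only consider it when the gap before the $k$--th foot lies on $\partial_0$. This excludes only the second foot of each band around a $\partial_j$ with $j\geq1$.

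\begin{lem}\label{lem:Encircle}
The operator $u^{[k]}$ is in the algebra generated by the left and right multiplications, the action of $H$, and the projections to weight spaces. If $z\in\cL$ is central, then $u^{[k]}z=\varepsilon(u)z$.
\end{lem}
\begin{proof}
We can assume that $u$ is a coefficient of the double braiding with $Y$. Then $u^{[k]}$ adds to a graph $x$ a stated arc colored by $Y$, with both ends at the top of the segment. This arc passes over the legs $k,\dots,2m$, goes down through the gap, and comes back under these legs. Slide its descending part along $\partial_0$ until it is next to the segment. The arc now consists of a piece $\gamma$ above $x$, a piece $\gamma'$ below $x$, and two vertical pieces next to the segment. Absorb the vertical pieces in the states. This expresses $u^{[k]}x$ as a sum of products $\gamma\,(hx)\,\gamma'$, for various states on $\gamma$ and $\gamma'$. The elements $h\in H$ are the coefficients of the $R$--matrices that move an end of the arc past the ends of $x$. The weight projections account for the modification of the product in \S\ref{sect:Signs}.

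If $z$ is central, then $z\in\cL^\flat$ by Lemma~\ref{lem:Commutant}, so any strand can cross the ends of $z$ near the segment. Centrality then says that $\gamma'$ can be moved from below $z$ to above $z$, with its ends fixed. After undoing the absorption, the whole arc lies above $z$, where it is trivial.
\end{proof}

We need one more observation. The braiding with a transparent module $X'$ is diagonal. So a weight vector $u\in\mathfrak u$ acts on $X\otimes X'$ or $X'\otimes X$ as it does on $X$, up to a nonzero scalar that depends only on the weights of $u$ and of the vector in $X'$, and that equals $1$ when $u$ has weight $0$.

\begin{prop}\label{prop:CenterL}
The center of $\cL$ is contained in $(\cO^\flat)^{\otimes2g}\otimes(\cA^\flat)^{\otimes(p-1)}$. If $p=1$, it is equal to $\tZ$.
\end{prop}
\begin{proof}
Group the legs into blocks: each leg of a genus band is a block, and the two legs of any other band form a block. Let $z$ be central. Suppose that $z$ lies in the transparent part for all blocks after the one starting with leg $k$. By Lemma~\ref{lem:Encircle} and the observation above, it also lies in the transparent part for this block. Conclude by descending induction.
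\end{proof}

For odd orders coprime to $d$, the next result is contained in \cite{GJS}, where it is proved with Poisson orders. Let $\kappa=\prod_i\mu(\kappa_i)^{d\ell}\in\cZ$. This function does not vanish at the representations with trivial holonomy along $\partial_0$.

\begin{prop}\label{prop:Azumaya}
If $p=1$, then $\cL[\kappa^{-1}]$ is an Azumaya algebra over $\tZ[\kappa^{-1}]$.
\end{prop}
\begin{proof}
Call \emph{sandwich} an operator $x\mapsto\sum a_jxb_j$ on $\cL[\kappa^{-1}]$. By Braun's criterion \cite[Theorem 4.1]{Bra}, a ring is Azumaya if some sandwich takes central values and sends $1$ to $1$. After composing with a multiplication, it suffices to find a sandwich with central values that takes the value $1$.

A coideal subalgebra of a finite-dimensional Hopf algebra is Frobenius \cite[Theorem 6.1]{Skr}. So $\mathfrak u$ contains a nonzero weight vector $\iota$ with $u\iota=\varepsilon(u)\iota$ for all $u\in\mathfrak u$. Let it act on one leg of $\cO$. Then $\iota(\cO)$ is a nonzero subspace of $\cO^\flat$, stable under the action on the other leg. It is an ideal of $\cO^\flat$, by the observation above. It contains an element with nonzero counit, so it contains $1$ by the antipode identity. Thus $\iota(\cO)=\cO^\flat$.

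For each band take the later of its two legs, and let $k_1>\dots>k_m$ be these indices. Put $J=\iota^{[k_m]}\cdots\iota^{[k_1]}$. When $\iota^{[k_j]}$ is applied, each leg after $k_j$ belongs to a band whose factor is already in $\cO^\flat$. So $J$ acts on a tensor product of weight vectors as $\iota^{\otimes m}$ does, up to a nonzero scalar. Hence $J(\cL)=\tZ$. Choose $x_0$, of some weight $\nu$, with $J(x_0)=1$.

By \eqref{eq:Corner}, each generator of $H$ agrees with a sandwich on each weight space of $\cL$. By Lemma~\ref{lem:Encircle}, $J$ agrees with a sandwich $J'$ on the weight space $\cL_\nu$. The projection $\pi$ to the weights in $\nu+\ell Q$ is also a sandwich, being a polynomial in the conjugations by the $\mu(\kappa_i)$. If $x\in\cL$ has weight in $\nu+\ell Q$, there is a nonzero $c\in\cZ$ with $cx\in\cL_\nu$. Then $cJ'(x)=J(cx)$ is central, and so is $J'(x)$ since $\cL$ is a domain. The sandwich $J'\pi$ has the required properties.
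\end{proof}

\section{Punctured surfaces}\label{sect:Punctured}

We begin with two facts about invariants.

\begin{lem}\label{lem:Descent}
Let $G$ act on an affine variety $Y$, and let $X$ be a finitely generated equivariant $\C[Y]$--module. Suppose that each component of $Y$ contains a point $y$ whose orbit is closed, and whose stabilizer acts trivially on the fiber $X_y$. Then $X/\C[Y]X^G$ is a torsion module.
\end{lem}
\begin{proof}
Since $G$ is reductive, $X^G$ surjects onto the invariants of the restriction of $X$ to the orbit of $y$. These invariants form $X_y$. So $y$ is not in the support of the quotient.
\end{proof}

\begin{lem}\label{lem:Links}
The algebra $\tZ^G$ is spanned by skeins $L^{[\ell]}$ such that $[L]$ has intersection number $0$ modulo $\delta$ with every class of $H_1(\Sigma;\Z)$.
\end{lem}
\begin{proof}
Every simple object of $\cF$ is a summand of some $(\Fr^*V)^{\otimes k}$, with $k$ divisible by $\delta$ if the object is transparent. Since $\cF$ is semisimple, $\tZ^G$ is spanned by graphs with $k_j$ strands colored by $\Fr^*V$ along the $j$--th band, joined by one coupon in $\End\bigl((\Fr^*V)^{\otimes\sum k_j}\bigr)$. Here $\delta$ divides $k_j$ for each genus band. By Schur--Weyl duality, the coupon is a linear combination of braids. We obtain links of weight $1$ in the required homology classes.
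\end{proof}

A punctured surface is the interior of some $\Sigma$. The skein algebras of the disk and of the annulus are generated by peripheral skeins, so we assume $m\geq2$. Let $\cW\subset\cL$ be the commutative algebra generated by $\tZ$ and the peripheral skeins. It is a quotient of
$$\cW'=\tZ\otimes_{(\cA_\cF^U)^{\otimes p}}(\cA^U)^{\otimes p}.$$

\begin{lem}\label{lem:Normal}
The ring $\cW'$ is normal, and $\Spec\cW$ is a connected component of $\Spec\cW'$.
\end{lem}
\begin{proof}
The polynomial ring $\cA^U$ is finite and flat over its polynomial subring $\cA_\cF^U=\C[\SLd]^G$. So $\cW'$ is finite and flat over the regular ring $\tZ$, and is Cohen--Macaulay. It is smooth over the points where the map
$$f\colon\Spec\tZ\to(\SLd/\!/G)^p$$
given by the boundary holonomies is smooth. By Serre's criterion, normality will follow if $f$ is smooth outside codimension $2$.

Let $r\colon\pi_1\Sigma\to G$ have regular boundary holonomies, and suppose that $H^0(\Sigma;\mathfrak{sl}_d)=0$ for the coefficients twisted by $r$. By duality $H^2(\Sigma,\partial\Sigma;\mathfrak{sl}_d)=0$, so $H^1(\Sigma;\mathfrak{sl}_d)\to H^1(\partial\Sigma;\mathfrak{sl}_d)$ is surjective. Also, $\SLd\to\SLd/\!/G$ is smooth at regular elements \cite{Ste}. Hence $f$ is smooth over $r$.

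Consider the nonzero elements of $\mathfrak{sl}_d$ of a given Jordan type, with $k+1$ distinct eigenvalues and with conjugacy classes of dimension $o$. We have $o\geq\max(2,2k)$. These elements form a cone of dimension $o+k$, and the representations fixing one given element have codimension $mo$. So the representations fixing some element of this type have codimension at least $mo-(o+k-1)\geq2$. This bounds the locus where $H^0\neq0$.

Away from this locus, each boundary holonomy is a smooth map to $G$. For $p=1$ this follows from the surjectivity above. For $p\geq2$, each boundary loop is part of a free basis of $\pi_1\Sigma$. The nonregular elements have codimension $3$ in $G$ \cite{Ste}, so $\cW'$ is normal.

Finally, $\cW$ is a domain that contains $\tZ$. It is therefore one of the factors of the normal ring $\cW'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Center} for punctured surfaces]
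Let $\mathbb K$ be the fraction field of $\cZ$. By Lemma~\ref{lem:Domain}, $\mathbb D=\mathbb K\otimes_\cZ\cL$ is a finite-dimensional division algebra. Let $\mathbb F$ be its center.

The commutative domain $\cA^\flat$ is finite over $\C[G]$, so its fiber over a generic point of a maximal torus is reduced. The stabilizer of this point is the torus, which is connected and hence acts trivially on this fiber. By Lemma~\ref{lem:Descent}, $\cA^\flat$ is generated by $\cA^U$ over $\C[G]$, up to torsion. The boundary holonomies are dominant maps, so $\mu_j(\cA^\flat)\subset\mathbb K\cW$ for all $j$. Proposition~\ref{prop:CenterL} then gives $\mathbb F\subset\mathbb K\cW$.

Let $z$ be central in $\cS^t(\Sigma)=\cL^U$. Since $m\geq2$, some point of $G^m$ has Zariski dense image, and therefore has a closed orbit and a trivial stabilizer. By Lemma~\ref{lem:Descent}, $\mathbb K\cL^\flat=\mathbb K\cL^U$. So $z$ commutes with $\mathbb K\cL^\flat$. By Lemma~\ref{lem:Commutant}, this is the centralizer of the division subalgebra $\mathbb A=\mathbb F\mu(\cA)$ of $\mathbb D$. The double centralizer theorem gives $z\in\mathbb A$. As $z\in\cL^\flat$, it lies in the center of $\mathbb A$.

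The algebra $\operatorname{Frac}(\cA^\flat)\otimes_{\cA^\flat}\cA$ is central simple, by Lemma~\ref{lem:Commutant}. The algebra $\mathbb A$ is obtained from it by extending scalars to the field $\mathbb F\mu(\cA^\flat)$, which is consequently the center of $\mathbb A$. Hence $z\in\mathbb K\cW$.

Now $z$ is integral over $\cZ$ and $\cW$ is normal, so $z\in\cW^G$. Since $G$ is reductive, $\cW^G$ is generated by $\tZ^G$ and the peripheral skeins. Apply Lemma~\ref{lem:Links}.
\end{proof}

\section{Closed surfaces of genus at least $2$}\label{sect:Closed}

Let $S$ be closed of genus $g\geq2$, and let $\Sigma$ be the complement of an open disk. Set $N=d^2-1$, and let $Y\subset G^{2g}$ be the scheme of representations with trivial boundary holonomy.

The product of commutators $\SLd^{2g}\to\SLd$ is flat with normal fibers \cite{AA,Bud}, and its fibers over central elements are irreducible \cite{Li}. The components of $Y$ are the quotients of the latter fibers by the free action of a finite group. So $Y$ is a normal complete intersection of codimension $N$. Every element of $\SLd$ is a commutator, so each component of $Y$ surjects onto $G^2$ by the first two coordinates. It therefore contains a representation with Zariski dense image, whose orbit is closed and whose stabilizer is trivial.

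Consider the left $\cL$--module
$$\cM=\cL/\cL\,\mu(\ker\varepsilon).$$
The action of $\cZ$ on $\cM$ factors through $\C[Y]$. The skein algebra $\cS^t(S)$ is the quotient of $\cS^t(\Sigma)$ by the slides over the missing disk. By Proposition~\ref{prop:Invariants} and (G1), it is the cokernel of
\begin{equation}\label{eq:Slide}
(\cL\otimes\cA)^U\to\cL^U,\qquad x\otimes a\mapsto x\mu(a)-\varepsilon(a)x.
\end{equation}
This gives a map $\cS^t(S)\to\cM^U$.

\begin{prop}\label{prop:Closed}
The module $\cM$ is torsion-free over $\C[Y]$, and the map $\cS^t(S)\to\cM^U$ is an isomorphism.
\end{prop}

The proof uses a finite resolution by good modules, which we obtain by homogenizing $\cA$. Let $\cR_k\subset\cA$ be the span of the coefficients of $V^{\otimes k}$, and let
$$\cR=\bigoplus_{k\geq0}\cR_ks^k\subset\cA[s].$$
This graded algebra is $\cO_q(\mathrm{Mat}_d)$, with its product twisted by the braiding. The central element $s^d\in\cR$ is the quantum determinant, and $\cR/(s^d-1)=\cA$. The map $\varepsilon$ makes $\C[s]$ a graded $\cR$--module, with trivial action of $U$.

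\begin{lem}\label{lem:Resolution}
The $\cR$--module $\C[s]$ has a resolution of length at most $N$ by free modules of finite rank. For $D$ large, it also has the $U$--equivariant resolution
$$F_k=\cR\otimes\bigl(\cR_+^{\otimes k}\otimes\C[s]\bigr)_{\leq D},\qquad 0\leq k\leq D,$$
obtained from the bar resolution by bounding the degree.
\end{lem}
\begin{proof}
Twisting by the braiding does not change the bar complex, up to isomorphism. So $\Tor_i^\cR(\C,\C)$ is the same as for the iterated Ore extension $\cO_q(\mathrm{Mat}_d)$. It is finite-dimensional, and vanishes for $i>d^2$.

Multiplication by $s$ is nilpotent on $\Tor_i^\cR(\C,\C[s])$, because $s^d$ is a central element of $\cR_+$. The exact sequence $0\to\C[s]\xrightarrow{s}\C[s]\to\C\to0$ shows that its cokernel is finite-dimensional, and that it is injective for $i\geq d^2$. Therefore $\Tor_i^\cR(\C,\C[s])$ is finite-dimensional, and vanishes for $i>N$. The minimal graded free resolution gives the first statement.

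Choose $D\geq d$ larger than all the degrees occurring in these Tor groups. The $F_k$ form a subcomplex of the bar resolution. The quotient is a complex of graded free modules that becomes acyclic after applying $\C\otimes_\cR-$. It is acyclic by the graded Nakayama lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:Closed}]
Make $\cL$ a right $\cR$--module through $\cR\to\cA\to\cL$. Since $s^d-1$ is not a zero divisor on $\cR$ or on $\C[s]$,
$$\Tor_i^\cR(\cL,\C[s])=\Tor_i^\cA\bigl(\cL,\C[s]/(s^d-1)\bigr).$$
The central subalgebra $\C[G]\subset\cA$ acts on $\C[s]/(s^d-1)$ by evaluation at $1$. So these Tor groups are supported on $Y$. By Lemmas~\ref{lem:Domain} and~\ref{lem:Resolution}, they are the homology groups of a complex of finitely generated projective $\cZ$--modules of length at most $N$, and $N$ is the codimension of $Y$. By the acyclicity lemma \cite[Lemme 1.8]{PS}, they vanish for $i>0$.

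The remaining group $\cM'=\cL\otimes_\cR\C[s]$ then has projective dimension at most $N$ over $\cZ$. Its associated primes have height at most $N$, so they are minimal primes of $Y$. Now $\cM'$ is the direct sum of the eigenspaces of $s$, whose eigenvalues are $d$--th roots of unity, and $\cM$ is the summand where $s=1$. Hence $\cM$ is torsion-free over $\C[Y]$.

We have also shown that $\cL\otimes_\cR F_\bullet$ is a finite resolution of $\cM'$. Its terms are good, by (G1) and (G3). Starting from the last term, (G1) shows that all its kernels and $\cM'$ are good. So the resolution remains exact after taking invariants.

Its term of degree $0$ is $\cL\otimes\C[s]_{\leq D}$, which shows that $\cL^U\to\cM^U$ is surjective. If $x\in\cL^U$ vanishes in $\cM$, then $x\otimes(1+s+\dots+s^{d-1})$ vanishes in $\cM'$. It is therefore the boundary of an invariant element of $\cL\otimes\cR_+\otimes\C[s]$. Setting $s=1$, we see that $x$ is in the image of \eqref{eq:Slide}.
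\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Center} for closed surfaces of genus at least $2$]
In $\cM$, the factor $\mu(\phi'\otimes y')$ of \eqref{eq:Moment} can be replaced by $\phi'(y')$. So $\mu(\cA)$ acts on $\cM$ by the coefficients of the double braiding, and
$$\cM^\flat=\{x\in\cM:\mu(\ker\varepsilon)x=0\}=\End_\cL(\cM)^{\mathrm{op}}.$$
This algebra contains $\cM^U=\cS^t(S)$ as a subalgebra.

Let $\mathbb K$ be the total ring of fractions of $\C[Y]$, and use a subscript for extension of scalars from $\cZ$ to $\mathbb K$. The ring $\tZ_{\mathbb K}$ is a product of fields, and $\cL_{\mathbb K}$ is Azumaya over it by Proposition~\ref{prop:Azumaya}. By Wedderburn's theorem, the center of $\cM^\flat_{\mathbb K}=\End_{\cL_{\mathbb K}}(\cM_{\mathbb K})^{\mathrm{op}}$ is the image of $\tZ_{\mathbb K}$.

Let $z$ be central in $\cM^U$. By Lemma~\ref{lem:Descent}, $\cM^U$ spans $\cM^\flat_{\mathbb K}$, so $z$ is central there. Let $\overline{\cZ}$ be the image of $\tZ$ in $\cM$. Since $\cM$ is torsion-free, it embeds in $\cM_{\mathbb K}$, and $z$ belongs to the total ring of fractions of $\overline\cZ$.

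The ring $\tZ\otimes_\cZ\C[Y]$ is \'etale over $\C[Y]$, hence normal. Its torsion-free quotient $\overline\cZ$ is a product of some of its factors, and is normal too. As $z$ is integral over $\C[Y]$, it lies in $\overline\cZ^G$, which is the image of $\tZ^G$. Apply Lemma~\ref{lem:Links}.
\end{proof}

\section{The torus}\label{sect:Torus}

Let $S$ be the torus. Let $\mathsf A$ be the category whose objects are the tensor products of the $\Lambda^i$, and whose morphisms are the skeins in a thickened cylinder that join an object at the bottom to an object at the top. Proposition~\ref{prop:Invariants} gives $\Hom_{\mathsf A}(T,T')=\Hom_U(T,\cA\otimes T')$. These spaces are graded by the winding number around the cylinder, modulo $d$. Gluing the top to the bottom identifies $\cS^t(S)$ with the quotient of $\bigoplus_T\End_{\mathsf A}(T)$ by the relations $ff'=f'f$. We write $\widehat f$ for the class of $f$.

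\subsection{A homomorphism to a quantum torus}
Let $\cD$ be the algebra with basis $x^\nu y^\lambda$, for $\nu,\lambda\in P$, where the $x^\nu$ and the $y^\lambda$ each multiply as in the group algebra of $P$, and where $x^\nu y^\lambda=q^{2(\nu,\lambda)}y^\lambda x^\nu$. The Weyl group $\mathfrak S_d$ and the group $\mathrm{SL}_2(\Z)$ act on $\cD$ by permuting the elements $[\nu,\lambda]=q^{-(\nu,\lambda)}x^\nu y^\lambda$. Let $\epsilon_1,\dots,\epsilon_d$ be the weights of $V$. For $v=(a,b)\in\Z^2$, put
$$p_v=\sum_{i=1}^d[a\epsilon_i,b\epsilon_i].$$

\begin{lem}\label{lem:Alpha}
For each $\lambda\in P$ there is a linear functor $f\mapsto f_\lambda$ from $\mathsf A$ to the free modules over a Laurent polynomial ring containing the $x^\nu$. It sends $T$ to the free module on its weight space $T_\lambda$, and
$$\alpha(\widehat f)=\sum_\lambda y^\lambda\Tr f_\lambda$$
defines an algebra homomorphism $\alpha\colon\cS^t(S)\to\cD^{\mathfrak S_d}$. This homomorphism respects the gradings by $(\Z/d)^2$. It sends the simple closed curve of primitive class $v$, threaded by $\PP{k,1}$, to $p_{kv}$.
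\end{lem}
\begin{proof}
First let $t$ be an indeterminate. Insert along the axis of the cylinder a strand colored by the simple module $V_\chi$ with highest weight vector $v_\chi$. Then $f\colon T\to T'$ induces a map $V_\chi\otimes T\to V_\chi\otimes T'$. For $\chi$ far from the walls, $u\mapsto v_\chi\otimes u$ identifies $T$ with the coinvariants of $V_\chi\otimes T$ under the $F_i$. We obtain maps $f_\lambda(\chi)\colon T_\lambda\to T'_\lambda$, functorial in $f$.

The algebra $\cA$ acts on $v_\chi$ through the coefficients of $R_{21}R$. These act by products of divided powers of the $F_i$, multiplied by Laurent polynomials in $t$ and the $q^{(\chi,\omega_i)}$. In the coinvariants, the divided powers can be transferred to the factor $T'$. So, for a web $f$, the entries of $f_\lambda(\chi)$ are Laurent polynomials in $t$ and the $q^{(\chi,\omega_i)}$. We treat the latter as variables, and set $x^\nu=q^{2(\chi+\rho,\nu)}$.

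The skein algebra of $S$ acts on the skein module of the solid torus, which has a basis of cores $[V_\chi]$. For $\chi$ far from the walls, $\widehat f$ sends $[V_\chi]$ to $\sum_\lambda\Tr f_\lambda(\chi)\,[V_{\chi+\lambda}]$. Hence $\alpha$ is an algebra homomorphism to difference operators, where $y^\lambda$ is the shift by $\lambda$. The longitude and the suitably oriented meridian, colored by $X$, act by the character of $X$ in the variables $y$ and $x$ respectively.

Over $\C(t)$, the skein algebra is spanned by links of weight $1$. These satisfy the HOMFLYPT relation once crossings are rescaled. By the commutation relations of Morton and Samuelson \cite{MS}, the skein algebra is therefore generated by the meridian and the longitude, with both orientations. So $\alpha$ takes its values in $\cD^{\mathfrak S_d}$, is graded, and intertwines the rotations of order $4$. The Dehn twist along the meridian extends to the solid torus, where it multiplies $[V_\chi]$ by $q^{\pm(\chi,\chi+2\rho)}$. Conjugation by $q^{(\chi,\chi+2\rho)}$ sends $[\nu,\lambda]$ to $[\nu+\lambda,\lambda]$. Thus $\alpha$ is $\mathrm{SL}_2(\Z)$--equivariant, which gives the last assertion.

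All these statements are identities between Laurent polynomials in $t$, so they specialize to our root of unity.
\end{proof}

\subsection{Injectivity}
Let $\dot{\mathbf U}$ be the modified form, with divided powers, of the quantum loop algebra of $\mathfrak{sl}_r$, specialized at $q$. Let $\mathbf k=(k_1\geq\dots\geq k_r)$ be a dominant weight. Let $\mathbf E$ be the quotient of $1_{\mathbf k}\dot{\mathbf U}1_{\mathbf k}$ by the span of the elements that factor through a weight whose dominant conjugate is strictly higher than $\mathbf k$. The following upper bound is part of the theory of Weyl modules and cells of quantum loop algebras \cite{CP,BN}.

\begin{lem}\label{lem:Loop}
The algebra $\mathbf E$ is a quotient of a finitely generated commutative domain of dimension $k_1-k_r$.
\end{lem}
\begin{proof}
We use two results of Chari and Pressley \cite[\S\S5--6]{CP}. First, the integral form has a triangular decomposition, whose outer factors are generated by the divided powers of the Drinfeld generators $X_{i,j}^\pm$. Its middle factor is generated by the Cartan part and by commuting elements $P_{i,j}$, with $P_{i,0}=1$. Second, on a weight vector killed by the positive part, and for $a\geq0$,
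$$P_{i,a}\doteq(X_{i,0}^+)^{(a)}(X_{i,1}^-)^{(a)},\qquad P_{i,-a}\doteq(X_{i,-1}^+)^{(a)}(X_{i,0}^-)^{(a)},$$
where $\doteq$ denotes equality up to a sign and a power of $q$.

Let $v$ be the image of $1_{\mathbf k}$ in the quotient of $\dot{\mathbf U}1_{\mathbf k}$ by the elements factoring through the higher weights above. It is killed by the positive part, so $\mathbf E$ is generated by the $P_{i,j}$. Fix $i$, drop it from the notation, and put $b=k_i-k_{i+1}$. The weights obtained by subtracting more than $b$ copies of the $i$--th simple root are excluded. Hence $P_{\pm a}v=0$ for $a>b$.

Let $w=(X_1^-)^{(b)}v$. The $\mathfrak{sl}_2$--relations for the pairs $(X_{-1}^+,X_1^-)$ and $(X_0^+,X_0^-)$ give $(X_1^-)^{(a)}v\doteq(X_{-1}^+)^{(b-a)}w$ and $w\doteq(X_0^-)^{(b)}P_bv$, for $0\leq a\leq b$. Since $X_0^+$ and $X_{-1}^+$ commute up to a power of $q$,
$$P_av\doteq(X_{-1}^+)^{(b-a)}(X_0^+)^{(a)}w\doteq(X_{-1}^+)^{(b-a)}(X_0^-)^{(b-a)}P_bv\doteq P_{a-b}P_bv.$$
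So $P_b$ is invertible in $\mathbf E$, and the $P_j$ are generated by $P_1,\dots,P_{b-1},P_b^{\pm1}$. Taking all $i$ together, $\mathbf E$ is a quotient of a localized polynomial ring in $k_1-k_r$ variables.
\end{proof}

\begin{prop}\label{prop:Injective}
The homomorphism $\alpha$ is injective.
\end{prop}
\begin{proof}
For $\lambda$ dominant, let $\Lambda^\lambda$ be the tensor product of exterior powers, in decreasing order, with highest weight $\lambda$. Every object of $\mathsf A$ is isomorphic to one of these. For $f\in\End_{\mathsf A}(\Lambda^\lambda)$, the map $f_\lambda$ is a scalar in $\C[x^\nu:\nu\in P]$. We claim that, if $f_\lambda=0$, then $f$ is a sum of morphisms factoring through objects $\Lambda^{\lambda'}$ with $\lambda'<\lambda$.

The claim implies the proposition. Indeed, choose a total order on the dominant weights that refines dominance and has finite initial segments. Write a nonzero element of $\ker\alpha$ as a sum of closures of endomorphisms of objects $\Lambda^{\lambda'}$, with the last weight $\lambda$ as early as possible. If $f$ is the term for $\lambda$, the coefficient of $y^\lambda$ in the image under $\alpha$ is $f_\lambda$. By the claim and the relations $ff'=f'f$, we can replace $\widehat f$ by earlier terms, a contradiction.

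To prove the claim we use ladders on the cylinder, as in \cite{CKM,Que}. Place $r\geq4$ uprights around the cylinder. Send $1_{\mathbf k}$ to $\Lambda^{k_1}\otimes\dots\otimes\Lambda^{k_r}$, or to $0$ if some $k_i$ is outside $\{0,\dots,d\}$. Send the divided powers of the Chevalley generators of $\dot{\mathbf U}$ to rungs. The defining relations are local, so this defines a functor for generic $t$. It restricts to the integral forms, because the spaces $\Hom_U(T,\cA\otimes T')$ have no torsion over $\C[t^{\pm1}]$. It therefore specializes to a functor from $\dot{\mathbf U}$ to $\mathsf A$, for each value of the total weight $\sum k_i$.

Every web in the cylinder is a linear combination of such ladders, if we allow additional uprights of weights $d$ and $0$. Indeed, as in \cite[\S5]{CKM}, we can use stumps (the tags of \cite{CKM}) to direct all edges upwards, prolong these stumps to the top or to the bottom by strands of weight $d$, and resolve the crossings. So any finite subset of $\End_{\mathsf A}(\Lambda^\lambda)$ is in the image of $1_{\mathbf k}\dot{\mathbf U}1_{\mathbf k}$, where $\mathbf k$ lists the factors of $\Lambda^\lambda$, preceded by some entries $d$ and followed by some entries $0$. Choose $\mathbf k$ with $k_1=d$ and $k_r=0$, so that this image contains $f$ and the meridians of all weights placed next to the axis.

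Transposition of partitions reverses dominance. So the weights killed in $\mathbf E$ are sent either to $0$ or to objects isomorphic to some $\Lambda^{\lambda'}$ with $\lambda'<\lambda$. These objects do not have the weight $\lambda$. Hence there is an algebra homomorphism
$$h\colon\mathbf E\to\C[x^\nu:\nu\in P][s^{\pm1}]$$
sending a ladder $u$ with winding number $j\in\Z$ to $u_\lambda s^j$.

Moving an upright of weight $d$ once around the cylinder gives a nonzero multiple of the identity in $\mathsf A$. So the image of $h$ contains $s^{\pm d}$. It also contains the $d-1$ fundamental characters in $x$, multiplied by powers of $s$. This image thus has dimension $d=k_1-k_r$. By Lemma~\ref{lem:Loop}, $h$ is injective.

Since $\alpha$ is graded, we can assume that $f$ is homogeneous modulo $d$. Using the upright of weight $d$ again, we can write $f$ as the image of a combination $u$ of ladders with the same winding number. If $f_\lambda=0$, then $h(u)=0$, so $u$ vanishes in $\mathbf E$. This proves the claim.
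\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Center} for the torus]
Let $z$ be central. Then $\alpha(z)$ commutes with $\sum_ix^{\epsilon_i}$ and with $\sum_iy^{\epsilon_i}$. If $\alpha(z)=\sum y^\lambda c_\lambda(x)$, the first condition gives $q^{2(\lambda,\epsilon_i)}=1$ for all $i$ whenever $c_\lambda\neq0$. The second condition is symmetric. Hence $\alpha(z)$ is a linear combination of orbit sums of elements $[\nu,\lambda]$ with $\nu,\lambda\in P^\flat$.

Write $(\nu,\lambda)=\sum_{j=1}^k\ell(a_j\epsilon_j,b_j\epsilon_j)$ with $k\leq d$, and put $v_j=(a_j,b_j)$. Then $\sum v_j\in\delta\Z^2$. Expand the product $p_{\ell v_1}\cdots p_{\ell v_k}$. The terms with $k$ distinct indices all have the same coefficient, because $(\epsilon_i,\epsilon_j)=-\frac1d$ for $i\neq j$. They add up to a nonzero multiple of the orbit sum of $[\nu,\lambda]$. The other terms form orbit sums of the same kind, with smaller $k$ and the same $\sum v_j$. By induction, $\alpha(z)$ is a linear combination of products $p_{\ell w_1}\cdots p_{\ell w_k}$ with $\sum w_j\in\delta\Z^2$.

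If $w=jv$ with $v$ primitive and $j\geq1$, then $p_{\ell w}$ is the image of the curve of class $v$ threaded by $\PP{j\ell,1}$. This is a polynomial in the $\PP{\ell,i}$, homogeneous of degree $j$ modulo $d$ when $\PP{\ell,i}$ has degree $i$. Therefore $\alpha(z)$ is the image of a linear combination of skeins $L^{[\ell]}$ with $[L]=0$ modulo $\delta$. Conclude by Proposition~\ref{prop:Injective}.
\end{proof}

The skein algebra of the sphere is a quotient of that of the disk, so the proof of Theorem~\ref{thm:Center} is complete.

\section{The conjectured generators}

\begin{proof}[Proof of Corollary~\ref{cor:Conjecture}]
If $\delta=1$, then $\ell=n$ and the homological condition is empty. By Theorem~\ref{thm:Transparent}, the components of $L^{[n]}$ can be moved to different levels. So $L^{[n]}$ is a product of threaded knots.

Suppose now that $\delta>1$, and let $\Sigma$ be the sphere with four holes. Then $\Spec\tZ=\SLd^3$, with one coordinate $g_j$ for each band. Let $K$ be a simple closed curve of weight $1$ running once along the first and third bands. The skein $z=K^{[\ell]}$ is central, since the intersection form is zero. It is a nonzero class function of $g_1g_3$.

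Consider the transformation $\sigma(g_1,g_2,g_3)=(\zeta g_1,\zeta^{-1}g_2,g_3)$, which acts through the grading of $\tZ$. It multiplies $z$ by $\zeta^{\pm1}\neq1$. On the other hand, for every weighted knot $K'$ the skein $K'^{[n]}\in\tZ$ has a degree divisible by $\delta$, and is fixed by $\sigma$.

Since $\delta$ divides $d$, there is $u\in\SLd$ conjugate to $\zeta u$. Choose $w$ so that $z$ does not vanish at $r=(u,u^{-1},w)$. The connected family $(huh^{-1},hu^{-1}h^{-1},w)$, for $h\in\SLd$, contains $r$ and $\sigma(r)$. The conjugacy classes of the four boundary holonomies are constant on it. Choose a point of $\Spec\cW$ over $r$, and lift the family to $\Spec\cW'$ by keeping the values of the peripheral skeins constant. By Lemma~\ref{lem:Normal}, this lift stays in $\Spec\cW$.

We obtain two points of $\Spec\cW$, over $r$ and $\sigma(r)$, at which all peripheral skeins and all $K'^{[n]}$ take the same values, while $z$ does not. So $z$ is not in the algebra that they generate.
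\end{proof}

\end{document}
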